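\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\OM}{\Omega\mathcal M}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\zer}{zer}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\begin{document}

\title[Strata on curves with planar singularities]{The closure of strata of abelian differentials on curves with planar singularities}
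\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closure of a stratum of abelian differentials in the projectivized Hodge bundle over the stack of all reduced pointed curves with planar singularities. The case of nodes is the theorem of Bainbridge, Chen, Gendron, Grushevsky and M\"oller. Their global residue condition persists, while their conditions at a node become inequalities between lengths of modules, one for each level through the singular point. The same inequalities characterize the limits of the trivial line bundle. The marked zeros may even be singular points, except for ordinary multiple points that separate all of their branches. Examples show that this exception is needed, and that for local complete intersection curves the global residue condition is no longer the only global obstruction.
\end{abstract}

\maketitle
\tableofcontents

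\section{Introduction}

\subsection{Background}
We work over $\CC$. Fix integers $\mu=(m_1,\dots,m_n)$ with sum $2g-2$. The stratum $\OM_g(\mu)$ parameterizes smooth curves of genus $g$ with distinct points $z_1,\dots,z_n$ and a differential with divisor $\sum m_iz_i$. Its dimension is
\[
N=2g-2+n+\epsilon,
\]
where $\epsilon=1$ if no $m_i$ is negative and $\epsilon=0$ otherwise. Bainbridge, Chen, Gendron, Grushevsky and M\"oller \cite[Theorem~1.3]{BCGGM1} determined the closure of $\PP\OM_g(\mu)$ in the projectivized Hodge bundle over $\overline{\mathcal M}_{g,n}$. A limit differential may vanish identically on some components, and their criterion asks for meromorphic differentials on these components, subject to conditions at the nodes and to a global residue condition.

Many natural families contain curves with worse singularities than nodes. Linear systems on smooth surfaces are one example, and the Hassett--Keel models of $\overline{\mathcal M}_{g,n}$ in \cite{AFSW} are another. Stable reduction does not give a usable description of the limit differentials on such a curve, because one would first have to know all of its stable limits. In this paper we give a criterion on the singular curve itself.

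A \emph{planar curve} is a connected reduced projective curve all of whose singularities are plane curve singularities. Its genus is the arithmetic genus. It is \emph{pointed of type $\mu$} if it comes with points $z_1,\dots,z_n$ such that each $z_i$ with $m_i\le0$ is a smooth point distinct from the other marked points. The \emph{marked zeros}, for which $m_i>0$, are allowed to coincide and to be singular points. Put
\[
m(q)=\sum_{z_i=q}m_i\quad(q\in X),\qquad P=-\sum_{m_i<0}m_iz_i .
\]
A \emph{pointed differential} is such a curve with a nonzero $\omega\in H^0(X,\omega_X(P))$, where $\omega_X$ is the dualizing sheaf. Up to scale, pointed differentials form a projective bundle over the stack of pointed planar curves. We call the closure of $\PP\OM_g(\mu)$ in this bundle the \emph{planar closure} of the stratum. Its restriction to the open substack $\overline{\mathcal M}_{g,n}$ is the incidence variety compactification of \cite{BCGGM1}.

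\subsection{Motivation via deformation to nodes}
In a degenerating family, the differential vanishes along each component of the central fiber to some order, and these orders sort the components into levels. Suppose that several levels pass through one singular point. If we perturb the local equation of each level separately, the levels become smooth and meet in nodes. At a node between two levels, a zero of order $d\ge0$ on the upper branch is matched by a pole of order $d+2$ on the lower one. So, apart from a double pole at each such node, every pole on a given level has to be paid for by a zero on a higher level. Our local condition expresses this on the singular curve, where poles have to be counted by the length of a module rather than branch by branch.

\subsection{Level functions}
Write $X_v$ for the irreducible components of $X$. A \emph{level function} assigns to each of them an integer $\ell(v)\le0$, and takes the value $0$, which is the \emph{top level}. The subcurves $X_{>L}$, $X_{\ge L}$ and $X_{=L}$ are the unions of the components whose level satisfies the indicated relation. A \emph{branch} is a point of the normalization lying over a singular point. Its level $\ell(b)$ is that of its component. For a subcurve $Y$, let $\partial Y$ be the set of branches that pass through a point of $Y$ and do not belong to $Y$.

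\subsection{Twisted differentials}
Let $\delta_q$ denote the $\delta$-invariant of $X$ at $q$.

\begin{df}\label{df:twisted}
A \emph{twisted differential of type $\mu$} on a pointed curve $X$ is a collection $\eta$ of nonzero meromorphic differentials on the normalizations of the components of $X$, with the following properties.
\begin{itemize}
\item[(0)] \textbf{(Orders at smooth points)} At a smooth point $q$ we have $\ord_q\eta=m(q)$.
\item[(1)] \textbf{(Total order at singular points)} At a singular point $q$ we have
\[
\sum_{b\text{ branch at }q}\ord_b\eta=m(q)-2\delta_q .
\]
\end{itemize}
\end{df}

\subsection{Compatibility with a level function}
Let $\cO$ be the local ring of a reduced curve germ, and let $h$ be a meromorphic function that is nonzero on every branch. Its \emph{pole length}, \emph{zero length} and \emph{order} are
\[
\pol(h)=\dim\frac{\cO}{\cO\cap h^{-1}\cO},\qquad
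\zer(h)=\dim\frac{\cO}{\cO\cap h\cO},\qquad
\ord h=\sum_b\ord_bh .
\]
One has $\ord h=\zer(h)-\pol(h)$, and $\pol(h)=0$ exactly when $h\in\cO$.

Fix a level function and a singular point $q$. Embed $(X,q)$ in $(\CC^2,0)$, and factor its equation as $F=F_1\cdots F_s$ by grouping the branches according to their level, from the highest to the lowest. The Poincar\'e residue $dx\wedge dy/dF_i$ generates the dualizing sheaf of $\{F_i=0\}$. Define a meromorphic function $h_i$ on this germ by
\begin{equation}\label{eq:hi}
\eta=\frac{h_i}{(F_1\cdots F_{i-1})^2}\cdot\frac{dx\wedge dy}{dF_i}\qquad\text{on }\{F_i=0\}.
\end{equation}
Other choices change $h_i$ by a unit. Its lengths are always computed on $\{F_i=0\}$.

\begin{df}\label{df:compatible}
A twisted differential is \emph{compatible} with $\ell$ if the following hold.
\begin{itemize}
\item[(2)] \textbf{(Length inequalities)} At every singular point and for $i=1,\dots,s$,
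\[
\pol(h_i)\le\ord h_1+\dots+\ord h_{i-1}.
\]
\item[(3)] \textbf{(Global residue condition)} If $L$ is a level and $Y$ is a connected component of $X_{>L}$ without marked poles, then
\[
\sum_{b\in\partial Y,\ \ell(b)=L}\Res_b\eta=0 .
\]
\end{itemize}
\end{df}

On a stable pointed curve these conditions are equivalent to those of \cite{BCGGM1}, see Example~\ref{ex:double}.

\subsection{Main result}
We call $q\in X$ a \emph{star point} if $X$ is the union of $r\ge2$ subcurves that are smooth at $q$, any two of which meet only at $q$ and are transverse there. For $r=2$ this is a separating node.

\begin{thm}\label{thm:main}
Let $(X,\omega,z_1,\dots,z_n)$ be a pointed differential on a planar curve, and suppose that no marked zero is a star point. It lies in the planar closure of $\PP\OM_g(\mu)$ if and only if there are a level function $\ell$ and a twisted differential $\eta$ of type $\mu$ such that
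\begin{itemize}
\item[(i)] the top level consists of the components on which $\omega$ does not vanish identically;
\item[(ii)] $\eta$ is compatible with $\ell$;
\item[(iii)] $\eta=\omega$ on the top level.
\end{itemize}
\end{thm}

If the marked points are smooth points, as they are in the usual moduli spaces of pointed curves, the hypothesis is vacuous and the theorem covers all planar curves. The necessity of the conditions never uses the hypothesis. For sufficiency we only need that $\eta$ \emph{has a pole at every star point}, meaning on at least one branch through it. By (1) this is automatic at an unmarked star point. Under this assumption we show that $\eta$ itself is a rescaled limit, with the given level function up to a multiple (Proposition~\ref{prop:smoothing}). Example~\ref{ex:star} shows that some assumption is needed at star points of each multiplicity. We do not decide which twisted differentials without a pole at a star point are limits.

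One might hope that for arbitrary Gorenstein curves the closure is still described by the global residue condition together with smoothability near each singular point. This fails already for complete intersections in three-space.

\begin{thm}\label{thm:lci}
There is a curve $X$ of genus four whose only singularity $q$ is a complete intersection of two quadrics in $\CC^3$, with a smooth marked point, a level function $\ell$ and a twisted differential $\eta$ of type $(6)$, such that:
\begin{itemize}
\item[(a)] $\eta$ satisfies the global residue condition;
\item[(b)] the germ of $(X,\ell,\eta)$ at $q$ occurs in the rescaled limit of a family of differentials on smooth curves whose zeros and poles stay away from the singular point;
\item[(c)] the pointed differential equal to $\eta$ on the top level and to zero elsewhere is not in the closure of $\PP\OM_4(6)$.
\end{itemize}
\end{thm}

\subsection{Related work}
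The description in \cite{BCGGM1} completed work of Gendron \cite{Gen}, Chen \cite{Che}, and Farkas and Pandharipande \cite{FP}. It was extended to $k$-differentials in \cite{BCGGM2}, refined to a smooth moduli space in \cite{BCGGM3}, and interpreted in logarithmic and non-archimedean geometry in \cite{CGHMS} and \cite{TT}. Grushevsky, Holmes and M\"oller \cite{GHM} treat positive characteristic away from an explicit finite set of primes. In these works the limit curves are nodal.

Other singularities appear in the work of Battistella and Bozlee \cite{BB} and of Chen and Chen \cite{CC} on a conjecture of Ranganathan and Wise, and in the work of Chen and Yu \cite{CY}. There one starts from a degeneration and contracts it to a Gorenstein curve, on which the differential generates the dualizing sheaf at the new singular points. Here the singular curve is given, any number of levels may meet at a point, and the problem is to decide whether a degeneration exists.

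Our proof does not use the nodal theorem, but it borrows several ideas. Twisted differentials, levels, and the derivation of (3) from Stokes' theorem are from \cite{BCGGM1}, and the auxiliary simple poles in Section~\ref{sec:suff} play the role of the modification differentials of that paper. The functions $R_Y$ in that section are analogues of the period equations in \cite[Section~3]{GHM}. Smoothing by a comparison of dimensions goes back to Eisenbud and Harris \cite{EH}, and was applied to strata in \cite{Che,FP}. For stable curves the dimension of the space of twisted differentials is computed in \cite[Theorem~1.6]{BCGGM2}. The new ingredients are the inequalities (2), the proofs that they are necessary and locally sufficient, and the dimension bound for planar curves.

\subsection{Applications}
Forgetting the differential is a proper map, and so is forgetting the marked zeros. Theorem~\ref{thm:main} and Proposition~\ref{prop:smoothing} therefore give the following.

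\begin{cor}
A pointed planar curve with no marked zero at a star point is a limit of pointed curves in $\PP\OM_g(\mu)$ if and only if it carries a twisted differential of type $\mu$ compatible with some level function.

If all $m_i$ are positive and $X$ has no star point, then $(X,\omega)$ is in the closure of the stratum in the Hodge bundle over unpointed planar curves if and only if conditions \textup{(i)--(iii)} can be satisfied for some $z_1,\dots,z_n\in X$.
\end{cor}

The local part of our argument applies to any line bundle (Theorem~\ref{thm:sections}). In particular it determines which line bundles on a planar curve are limits of trivial bundles on smooth curves (Corollary~\ref{cor:twisters}). On nodal curves such limits were studied by Main\`o \cite{Mai} and by Esteves and Medeiros \cite[Section~6]{EM}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the results we quote and fixes notation. Section~\ref{sec:examples} contains examples and the proof of Theorem~\ref{thm:lci}, and is not used afterwards. In Section~\ref{sec:sections} we prove that the conditions are necessary, and that (0)--(2) suffice if the line bundle is allowed to vary freely. In Section~\ref{sec:differentials} we use (3) to keep the line bundle canonical.

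\section{Planar curves and their deformations}\label{sec:prelim}

\subsection{Quoted results}
We use the following facts. For the first two see \cite[Section~4]{MRV} and \cite[Chapter~8]{BLR}.
\begin{itemize}
\item[(F1)] Planar curves of genus $g$ form a smooth algebraic stack of dimension $3g-3$, in which the smooth curves are dense. Any deformations of the singular germs of $X$ over a smooth base germ are induced by a deformation of $X$.
\item[(F2)] The relative Picard functor of a family of planar curves with a section is a smooth algebraic space of relative dimension $g$.
\item[(F3)] A stratum has local coordinates given by the periods on the first homology of the curve punctured at the poles, relative to the other marked points. For primitive quadratic differentials the same holds for the anti-invariant homology of the canonical double cover \cite[Corollary~2.3]{BCGGM2}.
\item[(F4)] A finite subscheme of $\CC^2$ supported at one point is a limit, in the Hilbert scheme, of curvilinear subschemes supported at that point (Brian\c con \cite{Bri}). Here \emph{curvilinear} means contained in a smooth curve germ.
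\end{itemize}
By (F3), the differentials with given residues in a stratum of genus $g$ with $n_0\ge1$ marked points that are not poles form a locus of dimension at most $2g-1+n_0$.

\subsection{Nearby curves}\label{sec:nearby}
Let $\cX\to S$ be a deformation of a planar curve $X$. We shrink $S$ whenever necessary. Near a singular point $q$ of $X$ the family is a hypersurface in $\CC^2\times S$. Choose a Milnor ball $D_q$ around $q$ whose closure contains no marked point other than $q$. For $s\in S$, the intersection $X_s\cap\partial D_q$ consists of one loop $c_b$ for each branch $b$ at $q$, oriented as the boundary of $X_s\cap D_q$. Removing slightly smaller closed balls from $X_s$ leaves one connected open Riemann surface $U_v(s)$ for each component $X_v$. These surfaces contain the loops $c_b$ and form fiber bundles $\cU_v\to S$.

\begin{lm}\label{lm:linking}
Every irreducible component of $X_s\cap D_q$ has at least one loop $c_b$ in its boundary. Two unions of such components, with no component in common, have the same intersection number as the corresponding unions of branches of $X$. In particular, any union of components of $X_s\cap D_q$ is connected.
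\end{lm}

\begin{proof}
A ball contains no compact curve. The intersection number of two curves in the ball is the linking number of their boundaries. This does not depend on $s$, and it is positive for distinct branches of $X$.
\end{proof}

Suppose that $X_s$ is smooth and that $\xi$ is a meromorphic differential on it with no pole in the closed balls. Given a subcurve $Y\subset X$, apply the residue theorem to the union of the $U_v(s)$ for $X_v\subset Y$ and the $X_s\cap D_q$ for $q\in Y$. This gives
\begin{equation}\label{eq:stokes}
\sum_{X_v\subset Y}\ \sum_{p\in U_v(s)}\Res_p\xi=\frac1{2\pi i}\sum_{b\in\partial Y}\int_{c_b}\xi .
\end{equation}

\subsection{Twisted sections}
Let $\cL_0$ be any line bundle on $X$, and let $z_1,\dots,z_k\in X$ be points with positive weights $m_i$. A \emph{twisted section} of $\cL_0$ with zeros $\sum m_iz_i$ is a rational section $\sigma$, nonzero on every component, such that $\ord(\sigma/e)=m(q)$ at every $q\in X$. Here $e$ is a generator of $\cL_0$ at $q$. Given a level function, we put at each singular point
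\begin{equation}\label{eq:hisection}
h_i=\frac{\sigma}{e}\cdot\frac{F_1\cdots F_{i-1}}{F_{i+1}\cdots F_s}\qquad\text{on }\{F_i=0\}.
\end{equation}
The intersection numbers between the levels cancel in pairs, so $\sum_i\ord h_i=m(q)$. We say that $\sigma$ is \emph{locally compatible} with $\ell$ if the $h_i$ satisfy (2).

The generator $e=dx\wedge dy/dF$ of $\omega_X$ has total order $-2\delta_q$ on the normalization, and for this generator \eqref{eq:hisection} is \eqref{eq:hi}. Thus conditions (0)--(2) say that $\eta$ is a locally compatible twisted section of $\omega_X(P)$ with zeros $\sum_{m_i>0}m_iz_i$.

\begin{df}
A \emph{smoothing} of $(\sigma,\ell)$ consists of a deformation $\cX\to\Delta$ of $X$ over a disc with smooth fibers $X_t$ for $t\ne0$, sections $z_i(t)$ through the $z_i$, an extension $\cL$ of $\cL_0$, a section $\xi$ of $\cL$, and an integer $a\ge1$, such that $\xi|_{X_t}$ has divisor $\sum m_iz_i(t)$ for $t\neq0$ and
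\[
\bigl(t^{a\ell(v)}\xi\bigr)\big|_{X_v}=\sigma|_{X_v}\qquad\text{for all }v .
\]
\end{df}

\section{Examples}\label{sec:examples}

\subsection{The length inequalities}
In this subsection the marked points are smooth. The inequality for $i=1$ says that $\eta$ is a regular section of the dualizing sheaf of $\{F_1=0\}$. If only one level passes through $q$, conditions (1) and (2) therefore say that $\eta$ generates $\omega_X$ at $q$.

\begin{exa}[Double points]\label{ex:double}
Consider $y^2=x^{2d}$, with the two branches on different levels. Let $o^+$ and $o^-$ be the orders of $\eta$ on the upper and lower branch. Then $\ord h_1=o^+$ and $\ord h_2=o^-+2d$, and the conditions become
\[
o^+\ge0,\qquad o^++o^-=-2d .
\]
For $d=1$ this is the condition of \cite{BCGGM1} at a node joining different levels. At a node within one level, a generator of $\omega_X$ has simple poles with opposite residues, which is their condition too.
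\end{exa}

\begin{exa}[The inequalities are not conditions on orders alone]
Take an ordinary quadruple point with one branch on the highest level, two on a middle level, and one on the lowest. Suppose that $h_2$ equals nonzero constants $c$ and $c'$ on the two middle branches. Then $\pol(h_2)$ is $0$ if $c=c'$ and $1$ otherwise. So $\ord h_1=0$ forces $c=c'$, whereas $\ord h_1\ge1$ allows any ratio.
\end{exa}

\begin{exa}[Triple points in genus three]
Let $X$ consist of two elliptic curves and a $\PP^1$, meeting in one ordinary planar triple point. Put the elliptic curves on the top level, with arbitrary nonzero holomorphic differentials. On $\PP^1$ take $dx/x^6$, where $x=0$ is the singular point and $x=\infty$ is marked. Then $h_1$ is regular of order $2$, the function $h_2$ has a double pole, and there is no residue. Hence all of these pointed differentials lie in the planar closure of $\PP\OM_3(4)$.
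\end{exa}

\subsection{Cautionary examples}
Both of the following arguments use that the boundary of a stratum has smaller dimension than the stratum, as in \cite[Lemma~3.6]{BCGGM1}. All pointed curves involved have finite automorphism groups.

\begin{exa}[A marked zero at a star point]\label{ex:star}
Let $X$ consist of $r\ge2$ elliptic curves through an ordinary planar $r$-fold point $q$. Its genus is $g=r+\gamma$ with $\gamma=\binom{r-1}2$. Let $\omega$ be holomorphic and nonzero on each component, and put $z_1=q$. Then $\omega$ is a twisted differential of type $(2g-2)$, compatible with the constant level function. The elliptic curves with their differentials depend on $2r$ parameters. The ways of gluing them to an ordinary planar point depend on exactly $2\gamma$ parameters, by the count in the proof of Proposition~\ref{prop:dim}. The total is $2g=\dim\OM_g(2g-2)$, so a general such differential is not in the planar closure.
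\end{exa}

\begin{proof}[Proof of Theorem~\ref{thm:lci}]
Take elliptic curves $E_1,E_2,E_3$, each with a local coordinate $x_j$ at the origin such that $dx_j$ is translation invariant, and take $\PP^1$ with coordinate $x_4$. Glue the four points $x_j=0$ to a point $q$ with local ring
\[
\Bigl\{(f_1,\dots,f_4):\ f_1(0)=\dots=f_4(0),\ \textstyle\sum_jf_j'(0)=0\Bigr\}.
\]
This is the elliptic fourfold point \cite{Smy}. It is the union of four lines $x_j\mapsto x_jv_j$ spanning $\CC^3$, with $\sum v_j=0$, and it is cut out by two quadrics. Since $\delta_q=4$, the resulting curve $X$ has genus four. Mark $x_4=\infty$. Put $\eta=c_j\,dx_j$ on $E_j$, at level $0$, and $\eta=c_4\,dx_4/x_4^8$ on $\PP^1$, at level $-8$. There are no residues, so (a) holds.

The three pairs $(E_j,dx_j)$, up to a common scalar, depend on five parameters, and $(c_1:c_2:c_3)$ adds two. The associated pointed differentials up to scale thus form an irreducible family of dimension $7=\dim\PP\OM_4(6)$. Its general member satisfies (c).

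It remains to prove (b) for general $(c_1:c_2:c_3)$ and a suitable $c_4$. Consider genus one curves $C$ with a quadratic differential whose divisor is $6q_4-2q_1-2q_2-2q_3$ and which is not a square. They exist, since we may choose $3q_4-q_1-q_2-q_3$ to be a nontrivial two-torsion class. The canonical double cover has two poles over each of $q_1,q_2,q_3$. The three differences of the loops around these pairs are independent anti-invariant homology classes. By (F3), the leading coefficients at the three double poles can therefore be prescribed generally. Dividing by an invariant differential $d\zeta$, we get a differential $\phi$ on $C$ with
\[
\phi=(c_j\zeta_j^{-2}+\cdots)\,d\zeta_j\quad(j\le3),\qquad \phi=(c_4\zeta_4^6+\cdots)\,d\zeta_4 ,
\]
where $\zeta_j$ is the local primitive of $d\zeta$ vanishing at $q_j$.

Now degenerate $C$ to a cone, as in \cite{Pin}. Embed it in $\PP^3$ with $q_1+\dots+q_4$ as the section at infinity. The vector of affine coordinates is $v_j/\zeta_j+O(1)$ near $q_j$, and $\sum v_j=0$ by the residue theorem. The dilated curves $t\cdot C$ are intersections of two quadrics, and they converge to the union of the four lines $\CC v_j$. The function $x_j=t/\zeta_j$ converges to the coordinate on the $j$-th line, and
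\[
-t\phi=\bigl(c_j+O(t)\bigr)dx_j\quad(j\le3),\qquad -t\phi=t^8\bigl(c_4+O(t)\bigr)\frac{dx_4}{x_4^8}.
\]
The zeros and poles of $\phi$ stay at infinity. This proves (b).
\end{proof}

\section{Smoothing twisted sections}\label{sec:sections}

The goal of this section is the following theorem.

\begin{thm}\label{thm:sections}
Let $\sigma$ be a twisted section of a line bundle on a planar curve, and let $\ell$ be a level function. Then $(\sigma,\ell)$ has a smoothing if and only if $\sigma$ is locally compatible with $\ell$.
\end{thm}

\begin{cor}\label{cor:twisters}
A line bundle on a planar curve is a limit of trivial bundles on smooth curves if and only if it has a twisted section with no marked zeros that is locally compatible with some level function.
\end{cor}

The corollary is the case $k=0$ of the theorem together with Proposition~\ref{prop:necessary} below.

\subsection{Proof of the main theorem: necessity}
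Let $\cX\to\Delta$ be a deformation of $X$ with smooth general fiber. The surface $\cX$ has isolated hypersurface singularities, so it is normal. Let $\cA$ be its completed local ring at $q\in X$, let $\cO=\cA/t\cA$, and let $K$ be the total ring of fractions of $\cO$. Each branch $b$ defines a valuation $\nu_b$ on $\cA$ with $\nu_b(t)=1$. For fractional ideals $M,M'\subset K$ write
\[
[M:M']=\dim M/(M\cap M')-\dim M'/(M\cap M').
\]
For a tuple of integers $a=(a_b)$ put
\[
I_a=\{f\in\cA[1/t]:\ \nu_b(f)\ge a_b\text{ for all }b\},\qquad
M_a=\bigl\{\bigl((t^{-a_b}f)|_b\bigr)_b:\ f\in I_a\bigr\}\subset K .
\]
Then $M_a$ is a fractional ideal isomorphic to $I_a/tI_a$.

\begin{lm}\label{lm:index}
We have $[\cO:M_a]=0$.
\end{lm}

\begin{proof}
Choose $x$ such that $\cA$ is finite over $\Lambda=\CC[[x,t]]$. The modules $\cA$ and $I_a$ have depth two, so they are free over $\Lambda$. Choose bases $(e_j)$ and $(f_j)$. The two modules agree after inverting $t$, so the determinant of $(f_j)$ with respect to $(e_j)$ is a power of $t$ times a unit $\upsilon\in\Lambda^\times$.

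Let $\Lambda'=\CC((x))[[t]]$. The ring $\cA\otimes_\Lambda\Lambda'$ is the product of the completed valuation rings of the $\nu_b$, and $I_a\otimes\Lambda'$ is generated over it by $T=(t^{a_b})_b$. Hence $(T^{-1}f_j)$ is a $\Lambda'$-basis of $\cA\otimes\Lambda'$. The determinant of multiplication by $T$ is a power of $t$. So the determinant of $(T^{-1}f_j)$ with respect to $(e_j)$ is a power of $t$ times $\upsilon$, and being a unit of $\Lambda'$ it equals $\upsilon$. Reducing modulo $t$, we obtain $\CC[[x]]$-bases of $M_a$ and $\cO$ whose transition determinant is a unit of $\CC[[x]]$. The order of this determinant is $[\cO:M_a]$.
\end{proof}

\begin{prop}\label{prop:necessary}
Let $\xi$ be a section of a line bundle on $\cX$ with $\xi|_X\ne0$ and with divisor $\sum m_iz_i(t)$ on $X_t$ for $t\neq0$. Let $-\ell(v)$ be its order along $X_v$. Then the rescaled limits $(t^{\ell(v)}\xi)|_{X_v}$ form a twisted section $\sigma$ with zeros $\sum m_iz_i$, locally compatible with $\ell$.
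\end{prop}

\begin{proof}
Near $q\in X$ write $\xi=ue$ and $\sigma=\bar ue$, where $e$ is a local generator. For small $t\neq0$ the winding number of $u$ along $c_b$ is $\ord_b\bar u$. The argument principle on $X_t\cap D_q$ gives $\ord\bar u=m(q)$. The same argument applies at smooth points, so $\sigma$ is a twisted section.

Fix $i$. Let $Y$ and $Z$ be the germs with equations $F_Y=F_1\cdots F_{i-1}$ and $F_Z=F_i\cdots F_s$, and write $K=K_Y\times K_Z$. Multiply $u\in\cA[1/t]$ by a power of $t$ so that $\nu_b(u)=0$ on $\{F_i=0\}$. Then $\nu_b(u)$ is negative on $Y$ and positive on $\{F_{i+1}\cdots F_s=0\}$. Put $a_b=-\nu_b(u)$ on $Y$ and $a_b=0$ on $Z$, and write $I=I_a$ and $M=M_a$. Normality gives
\[
I\subset\cA\qquad\text{and}\qquad uI\subset\cA .
\]
Let $M^Y=M\cap K_Y$, and let $M_Z$ be the image of $M$ in $K_Z$. Since $\cO\cap K_Y=F_Z\cO_Y$, Lemma~\ref{lm:index} gives
\begin{equation}\label{eq:additive}
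[F_Z\cO_Y:M^Y]+[\cO_Z:M_Z]=0 .
\end{equation}
If $f\in I$ vanishes on $Z$, then $uf$ is an element of $\cA$ that vanishes on $Z$. Hence $\bar u|_Y\cdot M^Y\subset F_Z\cO_Y$, and the first term of \eqref{eq:additive} is at least $-\ord(\bar u|_Y)$. Every element of $I$ vanishes on $Y$, so $M_Z=F_YJ$ for an ideal $J\subset\cO_Z$. From \eqref{eq:additive} and \eqref{eq:hisection} we get
\[
\dim\cO_Z/J\le\ord(\bar u|_Y)-(Y\cdot Z)_q=\ord h_1+\dots+\ord h_{i-1}.
\]
The same bound holds for the colength of the image $J_i$ of $J$ in $\cO_i=\cO/(F_i)$. Finally, for every $f\in I$ the element $uf\in\cA$ vanishes on $\{F_{i+1}\cdots F_s=0\}$. Thus $\bar uF_YJ_i\subset F_{i+1}\cdots F_s\,\cO_i$, that is, $h_iJ_i\subset\cO_i$. It follows that $\pol(h_i)\le\dim\cO_i/J_i$, which proves (2).
\end{proof}

This proves one direction of Theorem~\ref{thm:sections}.

\begin{proof}[Proof of Theorem~\ref{thm:main}, necessity]
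A point of the planar closure is the central fiber of a family over a disc whose other fibers lie in the stratum. Lift this family to a section $\xi$ of $\omega_{\cX/\Delta}(P)$ with $\xi|_X=\omega$. Proposition~\ref{prop:necessary} provides $\ell$ and $\eta$ satisfying (i), (iii) and (0)--(2). For $L$ and $Y$ as in (3), the left side of \eqref{eq:stokes} vanishes, and all branches in $\partial Y$ have level at most $L$. Multiplying by $t^L$ and letting $t\to0$ gives (3).
\end{proof}

\subsection{A parameter space for smoothings}\label{sec:W}
We will smooth a twisted section in several steps, so we need to know that a limit of smoothable sections is smoothable. The space constructed for this purpose is used again in Section~\ref{sec:differentials}.

Fix $X$, $\cL_0$, the zeros $z_1,\dots,z_k$, a twisted section $\sigma$ and a level function $\ell$. Choose distinct smooth points of $X$ other than the zeros, at least three on each component. We call them \emph{rigidifying points}, and we single out one of them, $o_v$, on each $X_v$. The curve with its rigidifying points has finite automorphism group. It is therefore a fiber of a family $\cX\to B$ over a smooth variety that is \'etale over the stack of such pointed curves. After an \'etale base change we may extend $\cL_0$ to a line bundle $\cL_B$, and choose further disjoint sections $p_1,\dots,p_\kappa$ through general points of $X$. We take at least one on each component, and so many that $H^0(X,\omega_X(-\sum p_j))=0$. The balls $D_q$ are chosen to avoid all these points.

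Let $S$ parameterize a point of $B$ together with smooth points $p_1',\dots,p_\kappa'$ of its fiber. Let $s_0\in S$ be given by $X$ and $p_j'=p_j$. On the family over $S$ put
\[
\cL=\cL_B\Bigl(\sum_j(p_j-p_j')\Bigr).
\]
Up to sign, the fiberwise differential of $S\to\Pic_{\cX/B}$ at $s_0$ is dual to the evaluation of $H^0(X,\omega_X)$ at the $p_j$, so it is surjective. Shrink $S$ so that this map is smooth. Then $S$ is versal, at each of its points, for the curve with its rigidifying points and its line bundle.

Let $W^\circ$ be the variety of tuples $(s,z,\xi,\tau)$, where $X_s$ is smooth, $z=(z_1,\dots,z_k)$ are points of $X_s$ other than the $o_v$, the section $\xi$ of $\cL_s$ has divisor $\sum m_iz_i$, and $\tau\in\CC^*$. The condition $\cL_s\cong\cO(\sum m_iz_i)$ defines a smooth locus of codimension $g$, because $S$ is smooth over the Picard space. Hence $W^\circ$ is smooth of pure dimension
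\begin{equation}\label{eq:dimW}
\dim B+\kappa+k-g+2 .
\end{equation}
Let $A$ be the variety of tuples $(s,z,\lambda,\tau)$, where now $s\in S$ and $\tau\in\CC$ are arbitrary, $z$ is as before, and $\lambda_v$ is a nonzero vector in the fiber of $\cL_s$ at $o_v$. Setting $\lambda_v=\tau^{\ell(v)}\xi(o_v)$ identifies $W^\circ$ with a closed subvariety of the open part of $A$ where $X_s$ is smooth and $\tau\ne0$. Let $W$ be the normalization of the closure of $W^\circ$ in $A$. From now on we restrict the finite map $W\to A$ to a small analytic neighborhood $A_0$ of the point $(s_0,z,(\sigma(o_v))_v,0)$. We write $X_w$ for the curve at $w\in W$.

\begin{lm}\label{lm:W}
The space $W$ has the following properties.
\begin{itemize}
\item[(a)] The section $\xi_v=\tau^{\ell(v)}\xi$ extends holomorphically to the pullback of $\cU_v$ to $W$, and vanishes only along the marked zeros.
\item[(b)] Each $w\in W$ determines a twisted section $\sigma^w$ on $X_w$ that has a smoothing. If $\tau(w)=0$, then $\sigma^w=\xi_v(w)$ on $U_v$, and the level of $U_v$ is $\ell(v)$. If $\tau(w)\ne0$, then $\sigma^w=\tau^{-\ell(v)}\xi_v(w)$ on $U_v$, and the level function is constant.
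\item[(c)] Let $\sigma'$ be a twisted section of $\cL_s$ with zeros $\sum m_iz_i'$, and suppose that $(s,z',(\sigma'(o_v))_v,0)\in A_0$. If $\sigma'$ has a smoothing in which $U_v$ has level $\ell(v)$, then $\sigma'=\sigma^w$ for some $w$ over this point.
\end{itemize}
\end{lm}

\begin{proof}
(a) The pullback of $\cU_v$ is smooth over $W$ with connected fibers, so it is normal. The section $\xi_v$ is meromorphic on it, since it is algebraic over $W^\circ$. Apart from the marked zeros, its divisor lies over $W\setminus W^\circ$ and is therefore pulled back from a Weil divisor on $W$. This Weil divisor is zero, because $\xi_v(o_v)=\lambda_v$ is holomorphic and nowhere zero.

(b) Choose an arc $\Delta\to W$ through $w$ that maps the punctured disc to $W^\circ$. If $\tau(w)=0$, parameterize it so that $\tau=t^a$. Every component of $X_w$ contains some $U_v$, and there $\xi=\tau^{-\ell(v)}\xi_v$. The claim follows from (a) and Proposition~\ref{prop:necessary}.

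(c) By versality the smoothing is pulled back from $S$. Setting $\tau=t^a$ gives an arc in $A$ through the given point that maps the punctured disc to $W^\circ$. It lifts to $W$, and we take for $w$ the image of the origin.
\end{proof}

We now describe how to deform a twisted section by local formulas. Suppose that at each singular point $q$ we are given deformations $F_{i,\theta}$ of the $F_i$, and deformations $h_{i,\theta}$ of the $h_i$ as holomorphic nowhere vanishing functions on the part of $\{F_{i,\theta}=0\}$ near $\partial D_q$. Both depend holomorphically on a parameter $\theta\in(\CC^d,0)$. By (F1) there is a deformation $X_\theta$ of $X$ with local equations $\prod_iF_{i,\theta}$. Extend the marked zeros at smooth points of $X$ to sections. On the union of the $U_v(\theta)$ take the line bundle of the divisor $\sum m_iz_i$ formed by these zeros, with its canonical section $\sigma_\theta$. Glue it to the trivial bundle with generator $e$ on $X_\theta\cap D_q$ by formula \eqref{eq:hisection}. For $\theta=0$ we recover $(\cL_0,\sigma)$. The construction only joins pieces of equal level into one component, so $\ell$ induces a level function on $X_\theta$.

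\begin{lm}\label{lm:closed}
Suppose that, for a sequence of parameters $\theta\to0$, the section $\sigma_\theta$ extends to a twisted section on $X_\theta$ that has a smoothing for this level function, and that its marked zeros converge to those of $\sigma$. Then $(\sigma,\ell)$ has a smoothing.
\end{lm}

\begin{proof}
The deformation is pulled back from $S$. By Lemma~\ref{lm:W}(c) we have $\sigma_\theta=\sigma^{w_\theta}$ for points $w_\theta\in W$ whose images in $A$ converge. Since $W\to A$ is finite, a subsequence converges to a point $w$ with $\tau(w)=0$. Part (a) gives $\sigma^w=\sigma$, and part (b) gives the smoothing.
\end{proof}

\subsection{A determinantal form for meromorphic functions}
The next lemma is what allows us to move the zeros and the poles of $h_i$ independently of each other. Put $R=\CC\{x,y\}$. For $\alpha\in R^2$, let $V(\alpha)$ be the scheme defined by its two entries.

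\begin{lm}\label{lm:matrix}
Let $h$ be a meromorphic function on the reduced germ $\{F=0\}$, nonzero on every branch. There are $\alpha,\beta\in R^2$ such that $F=\det(\alpha,\beta)$, such that $\beta=h\alpha$ on $\{F=0\}$, and such that $V(\alpha)$ and $V(\beta)$ have lengths $\pol(h)$ and $\zer(h)$.
\end{lm}

\begin{proof}
Let $\cO=R/(F)$, and consider the surjection $R^2\to\cO+h\cO$ sending $(f,f')$ to $f'-fh$. Its target has depth one, so its kernel is free of rank two. Let $(\alpha_1,\beta_1)$ and $(\alpha_2,\beta_2)$ be a basis. Then $\beta=h\alpha$ on the curve. The target is supported on the curve and has length one at the generic point of each branch. Thus $\det(\alpha,\beta)$ is $F$ times a unit, which we absorb into the first basis vector. The two projections of the kernel are the ideals $(\alpha_1,\alpha_2)$ and $(\beta_1,\beta_2)$. They are the preimages in $R$ of $\cO\cap h^{-1}\cO$ and $\cO\cap h\cO$.
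\end{proof}

\begin{lm}\label{lm:split}
Let $\alpha$ be a pair of holomorphic functions near a closed ball, with $V(\alpha)$ supported at the center and of length $d=d_1+\dots+d_r$, where all $d_j>0$. By adding an arbitrarily small pair of polynomials of degree less than $d$, one can make $V(\alpha)$ consist of curvilinear schemes of lengths $d_1,\dots,d_r$ at $r$ distinct points close to the center.
\end{lm}

\begin{proof}
Apply (F4), and then split each curvilinear scheme along a smooth curve containing it. This exhibits $V(\alpha)$ as a limit of subschemes $Z$ of the required form. Choose monomials that form a basis of $\cO_{V(\alpha)}$. For $Z$ close to $V(\alpha)$ they also form a basis of $\cO_Z$. Hence there is a unique pair $\varrho_Z$ of linear combinations of them that agrees with $\alpha$ on $Z$, and $\varrho_Z\to0$ as $Z\to V(\alpha)$. The scheme $V(\alpha-\varrho_Z)$ contains $Z$ and has length $d$ in the ball, by conservation of intersection numbers. So it equals $Z$.
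\end{proof}

\subsection{Construction of the smoothing}

\begin{proof}[Proof of Theorem~\ref{thm:sections}]
Let $\sigma$ be locally compatible with $\ell$. We apply Lemma~\ref{lm:closed} twice, each time working at all singular points simultaneously, and then plumb.

\smallskip
\emph{Step 1. Reduction to ordinary multiple points whose branches lie on distinct levels.}
Fix a singular point $q$. Cut the interval of length
\[
\sum_i\zer(h_i)=\sum_i\pol(h_i)+m(q)
\]
into consecutive pieces in two ways. In the first the pieces, called \emph{sources}, have lengths $\zer(h_1),\dots,\zer(h_s)$. In the second the pieces, called \emph{sinks}, have lengths $\pol(h_1),\dots,\pol(h_s)$, followed by the orders of the marked zeros at $q$. Discard pieces of length zero. Let $d_{ij}$ be the length of the overlap of source $i$ with sink $j$, and join the two if $d_{ij}>0$. The resulting graph is a forest, since the overlaps are linearly ordered and those in any one piece are consecutive. Condition (2) can be rewritten as
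\[
\sum_{i\le j}\pol(h_i)\le\sum_{i<j}\zer(h_i).
\]
So the sink of $h_j$ is joined only to sources $i<j$.

Choose pairs $\alpha_i,\beta_i$ for $(F_i,h_i)$ by Lemma~\ref{lm:matrix}, and take $D_q$ so small that none of them vanishes on its closure except possibly at $q$. We perturb them in three stages.

First, by Lemma~\ref{lm:split}, arrange that $V(\beta_i)$ consists of one curvilinear scheme of length $d_{ij}$ for each sink $j$ joined to $i$. Arrange also that each nonempty $V(\alpha_j)$ is curvilinear and supported at one point, and assign it to the sink of $h_j$.

Second, compose each $\alpha_i$ and each $\beta_i$ with its own affine transformation of $\CC^2$ close to the identity. Take the linear parts to be general. Choose the translations successively along each tree of the forest, starting with a general small one, so that all the schemes assigned to a sink $j$ are supported at the same point $q_j$. The points $q_j$ are distinct. For two sinks in different trees this follows from the initial choice. For two sinks in one tree, the difference is a nonempty sum of nonzero vectors, each transformed by its own general linear map. The schemes of length at least two at a given $q_j$ have distinct tangent lines. Moreover $V(\alpha_i)\cap V(\beta_i)=\emptyset$, since source $i$ is not joined to the sink of $h_i$.

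Third, replace $\alpha_i$ by $G_i\alpha_i$ for a general matrix $G_i\in\GL_2(\CC)$ close to the identity. Put $F_i'=\det(\alpha_i,\beta_i)$, and define $h_i'$ on $C_i=\{F_i'=0\}$ by $\beta_i=h_i'\alpha_i$. The function $F_i'$ is a general member of the linear system spanned by the products of an entry of $\alpha_i$ with an entry of $\beta_i$. The base scheme of this system is the curvilinear scheme $V(\alpha_i)\sqcup V(\beta_i)$. At a base point a general member is smooth. Its tangent line is that of the base scheme if the length is at least two, and is general otherwise. Together with the Bertini--Sard theorem this shows that the $C_i$ are smooth and pairwise transverse, that $C_i$ contains $q_j$ only if $q_j$ is one of its base points, and that no three of them meet outside the $q_j$.

The divisor of $h_i'$ on $C_i$ is $V(\beta_i)-V(\alpha_i)$. Place each marked zero at the point $q_j$ of its sink. At such a point the $h_i'$ are regular and their orders add up to the order of the marked zero. At the sink of $h_j$ the lowest branch is $C_j$. There the functions $h_i'$ on the other branches are regular of orders $d_{ij}$, and $h_j'$ has a pole of order $\sum_id_{ij}$. At all other points the $h_i'$ are units. We have thus obtained a locally compatible twisted section, on a curve with singularities of the announced kind. The perturbations can be made arbitrarily small, and they all belong to one finite-dimensional holomorphic family. By Lemma~\ref{lm:closed} it suffices to smooth the perturbed sections.

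\smallskip
\emph{Step 2. Reduction to nodes that join distinct levels and carry no marked zero.}
Now the germs $\{F_i=0\}$ are smooth and pairwise transverse. Put $d_i=\ord h_1+\dots+\ord h_i$. Then $d_0=0$, $d_s=m(q)$, and all $d_i\ge0$ by (2). Let $F_0=1$, and let $F_{s+1}$ be a general linear form. On $\{F_i=0\}$ we have
\[
h_i=e_i\,F_{i+1}^{\,d_i}\big/F_{i-1}^{\,d_{i-1}}
\]
for a unit $e_i\in R$. Subtract general small constants from $F_1,\dots,F_{s+1}$, and deform $h_i$ by the same formula. The first $s$ curves now meet only in nodes. At the intersection of the $i$-th and the $(i+1)$-st curve, for $i<s$, the function $h_i$ has a zero of order $d_i$ and $h_{i+1}$ has a pole of order $d_i$. The only other zero or pole is a zero of $h_s$ of order $m(q)$ at a smooth point, where we place the marked zeros. The result is locally compatible, and Lemma~\ref{lm:closed} applies again.

\smallskip
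\emph{Step 3. Plumbing.}
At a node between levels $L_1>L_2$, put $c=1+\ord h_1\ge1$. Choose coordinates $x$ and $y$ on the upper and lower branch such that $\sigma=x^ce$ and $\sigma=y^{-c}e$ on them. Let $a$ be a common multiple of the numbers $c$ of all nodes, and smooth each node by
\[
xy=t^{a(L_1-L_2)/c}.
\]
Glue the line bundle and define $\sigma_t$ on the $U_v(t)$ as before, using the transition functions $x^c$ and $y^{-c}$. The sections $t^{-a\ell(v)}\sigma_t$ extend across the nodes, because $t^{-aL_1}x^c=t^{-aL_2}y^{-c}$. This is a smoothing of $(\sigma,\ell)$.
\end{proof}

\section{Smoothing twisted differentials}\label{sec:differentials}

\subsection{The number of parameters}
We say that a collection of pointed curves with twisted differentials \emph{depends on at most $d$ parameters} if all its members occur, up to isomorphism, in countably many algebraic families with bases of dimension at most $d$. The differentials are not taken up to scale.

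\begin{prop}\label{prop:dim}
Consider pointed planar curves of type $\mu$ with at least three marked points of order zero on each component.
\begin{itemize}
\item[(a)] The twisted differentials compatible with some level function depend on at most $N$ parameters.
\item[(b)] Those that are compatible with the constant level function, have a pole at every star point, and do not belong to $\OM_g(\mu)$ depend on at most $N-1$ parameters.
\end{itemize}
\end{prop}

\begin{proof}
We may fix all discrete data. Let $V$, $Q$ and $E$ be the numbers of components, singular points and branches, and let $g_v$ be the geometric genus of $X_v$. At a singular point $q$, let $r_q$ be the number of branches, $e_q$ the number of branches on which $\eta$ has a pole, and $k_q$ the number of marked zeros. Put $\gamma_q=\delta_q-r_q+1$. Then
\begin{equation}\label{eq:genus}
g=\sum_vg_v+\sum_q\gamma_q+E-V-Q+1 .
\end{equation}
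The number $n'$ of distinct smooth marked points is at most $n-\sum k_q$.

\smallskip
\emph{The singular points.} Fix the pointed normalization. The curve is recovered from it by choosing a subalgebra at each $q$; compare \cite{Ish}. Let $\mathfrak n$ be the radical of the normalization of $\cO_{X,q}$. The maximal ideal $\mathfrak m$ of $\cO_{X,q}$ has codimension $\gamma_q$ in $\mathfrak n$ and contains $\mathfrak n^c$ for $c=2\delta_q$. Since $q$ is planar, the algebra $\cO_{X,q}/\mathfrak n^c$ is generated by a pair in $(\mathfrak n/\mathfrak n^c)^2$. The pairs that generate one given algebra form a nonempty open subset of $(\mathfrak m/\mathfrak n^c)^2$. Hence the algebra depends on at most $2\gamma_q$ parameters. For $r_q\ge2$ a general pair defines an ordinary multiple point, and for $r_q=1$ it defines a smooth point. So ordinary multiple points depend on exactly $2\gamma_q$ parameters, and all other singular points on fewer.

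\smallskip
\emph{The residues.} For each level $L$ define a graph $\Gamma_L$. Its vertices are the components of level $L$, the singular points whose highest level is $L$, the connected components of $X_{>L}$ without marked poles, and one more vertex $\infty$. Each branch of level $L$, through a point $q$, gives an edge starting at its component. This edge ends at $q$ if $L$ is the highest level at $q$. Otherwise it ends at the connected component of $X_{>L}$ containing $q$, or at $\infty$ if that component has a marked pole. Each marked pole of level $L$ gives an edge from its component to $\infty$.

Assign to each edge the corresponding residue of $\eta$. At every vertex other than $\infty$ these numbers add up to zero. At the three kinds of vertices this holds by the residue theorem, by the regularity of $h_1$, and by (3). The graph is bipartite, so up to signs these equations form its incidence matrix with the row of $\infty$ removed. Their rank is the number of vertices other than $\infty$ minus the number of connected components of $\Gamma_L$ not containing $\infty$. The latter correspond to the connected components of $X_{\ge L}$ without marked poles. Summing over $L$, the numbers of connected components telescope, and the total rank is $V+Q-\epsilon$.

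The residue at a branch without a pole is zero, so we delete the corresponding $E-\sum e_q$ columns. The residues at the poles of $\eta$ then satisfy a linear system of rank
\begin{equation}\label{eq:rank}
\rho\ge V+Q-\epsilon-E+\sum_qe_q .
\end{equation}
Equality holds only if every deleted edge is a bridge of its graph.

\smallskip
\emph{The count.} Regard the branches as marked points of the normalization. By (F3), the normalization with its differentials depends on at most $\sum_v(2g_v-1)+n'+E-\rho$ parameters. Add $2\sum\gamma_q$, and use \eqref{eq:genus} and \eqref{eq:rank}. The total is at most
\[
2g-2+n'+\epsilon-\sum_q(e_q-1)\ \le\ N-\sum_q(e_q+k_q-1).
\]
If $k_q=0$, then $e_q\ge1$ by (1). This proves (a).

Suppose that the level function is constant and that the bound $N$ is attained. Then the smooth marked points are distinct, every singular point is an ordinary multiple point with $e_q+k_q=1$, and \eqref{eq:rank} is an equality. If $k_q=0$, then $\eta$ generates $\omega_X$ at $q$, so $e_q=r_q\ge2$, which is impossible. Hence $e_q=0$, and all edges at $q$ are bridges. So every singular point is a star point at which $\eta$ has no pole. This proves (b).
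\end{proof}

\subsection{Proof of the main theorem: sufficiency}\label{sec:suff}
We prove a statement that also prescribes the lower levels.

\begin{prop}\label{prop:smoothing}
Let $\eta$ be a twisted differential of type $\mu$ on a pointed planar curve, compatible with $\ell$ and with a pole at every star point. Then $(\eta,\ell)$ has a smoothing with $\cL=\omega_{\cX/\Delta}(P)$ whose fibers over $t\neq0$ lie in $\OM_g(\mu)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}, sufficiency]
No marked zero is a star point, so $\eta$ has a pole at every star point by (1). In the smoothing given by Proposition~\ref{prop:smoothing}, the section $\xi|_X$ equals $\eta$ on the top level and vanishes on the other components. By (i) and (iii) it is $\omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smoothing}]
Add three general marked points of order zero to each component. They can be forgotten at the end, so we include them in $\mu$. Carry out the construction of Section~\ref{sec:W} for $\sigma=\eta$, with the marked points of order at most zero as rigidifying points and with $\cL_B=\omega_{\cX/B}(P)$. Then $\dim B=3g-3+n-k$, and \eqref{eq:dimW} gives
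\[
\dim W=2g-1+n+\kappa .
\]
By Theorem~\ref{thm:sections} and Lemma~\ref{lm:W}(c), there is a point $w_0\in W$ over $s_0$ with $\tau(w_0)=0$ and $\sigma^{w_0}=\eta$. We work in a small neighborhood of $w_0$.

Over $W^\circ$ the section $\xi$ is a differential with divisor $\sum_{i=1}^nm_iz_i+\sum_j(p_j'-p_j)$. We want $p_j'=p_j$ for all $j$. Imposing these equations directly could leave a locus of too large dimension inside $\{\tau=0\}$. We therefore replace some of them by equations that remember the global residue condition.

\smallskip
\emph{The equations.} By Lemma~\ref{lm:W}(a), the functions
\[
\rho_j=\Res_{p_j}\xi_v\quad(p_j\in X_v),\qquad \pi_b=\frac1{2\pi i}\int_{c_b}\xi_v\quad(b\text{ a branch of }X_v)
\]
are holomorphic on $W$. Moreover $\rho_j=0$ exactly when $p_j'=p_j$, and $\pi_b(w_0)=\Res_b\eta$.

Let $\cY$ be the set of subcurves without marked poles that are connected components of $X_{\ge L}$ for some $L$. It contains $X$ exactly when $\epsilon=1$. For $Y\in\cY$ with $Y\ne X$, let $L(Y)$ be the highest level of a branch in $\partial Y$, and define the holomorphic function
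\[
R_Y=\sum_{b\in\partial Y}\tau^{L(Y)-\ell(b)}\pi_b .
\]
The curve $Y$ is a connected component of $X_{>L(Y)}$, so $R_Y(w_0)=0$ by (3). Over $W^\circ$, formula \eqref{eq:stokes} reads
\begin{equation}\label{eq:RY}
\sum_{p_j\in Y}\tau^{-\ell(p_j)}\rho_j=\tau^{-L(Y)}R_Y ,
\end{equation}
where the right side is to be read as zero if $Y=X$.

For each $Y\in\cY$ choose an index $j(Y)$ such that $p_{j(Y)}$ lies on the lowest level of $Y$. The point $p_{j(Y)}$ determines $Y$, so these indices are distinct. Let $\Sigma\subset W$ be defined by
\[
R_Y=0\quad(Y\in\cY,\ Y\ne X),\qquad\quad\rho_j=0\quad(j\notin j(\cY)).
\]
These are $\kappa-\epsilon$ equations, and all hold at $w_0$. Hence
\begin{equation}\label{eq:lower}
\dim_{w_0}\Sigma\ge N+1 .
\end{equation}

\smallskip
\emph{All $\rho_j$ vanish on $\Sigma$.} Let $Y\in\cY$ have lowest level $L$, and let $Y_1,\dots,Y_r$ be the connected components of $X_{>L}$ contained in $Y$. They belong to $\cY$, and $L(Y_i)=L$ because $Y$ is connected. Subtract the identities \eqref{eq:RY} for the $Y_i$ from the one for $Y$, and multiply by $\tau^L$. We get
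\[
\sum_{p_j\in Y,\ \ell(p_j)=L}\rho_j=\tau^{L-L(Y)}R_Y-\sum_{i=1}^rR_{Y_i},
\]
without the first term on the right if $Y=X$. Since $L>L(Y)$, both sides are holomorphic, and the identity holds on all of $W$. On $\Sigma$ the right side vanishes. So do all terms on the left other than $\rho_{j(Y)}$, since their indices are not in $j(\cY)$. Hence $\rho_{j(Y)}=0$ as well.

For $w\in\Sigma$ we conclude that $\cL$ restricts to $\omega_{X_w}(P)$. By Lemma~\ref{lm:W}(b) and Proposition~\ref{prop:necessary}, $\sigma^w$ is a twisted differential of type $\mu$ satisfying (2).

\smallskip
\emph{Points of $\Sigma$ with $\tau=0$ satisfy \textup{(3)}.} Let $w$ be such a point and let $L$ be a level. By Lemma~\ref{lm:linking}, the part of $X_w\cap D_q$ above level $L$ is connected or empty for every $q$. The connected components $Y_w$ of $(X_w)_{>L}$ therefore correspond bijectively to the connected components $Y$ of $X_{>L}$. Corresponding components meet the same balls and contain the same marked poles.

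Suppose that $Y$ has no marked pole. For a singular point $q\in Y$, apply the residue theorem to the normalization of $(X_w)_{=L}\cap D_q$. The sum of all residues of $\sigma^w$ on it equals the sum of the $\pi_b(w)$ over the branches $b$ of level $L$ at $q$. At a singular point of $X_w$ on this curve that is not on $Y_w$, the highest level is $L$, so the residues of level $L$ there add up to zero. Summing over $q$, we find that the sum in (3) for $Y_w$ and $L$ is
\[
\sum_{b\in\partial Y,\ \ell(b)=L}\pi_b(w).
\]
This sum is empty unless $L=L(Y)$, and then it equals $R_Y(w)=0$.

\smallskip
\emph{Points of $\Sigma$ near $w_0$ with $\tau\ne0$ have a pole at every star point.} Otherwise there is a sequence of such points $w\to w_0$, with star points $q'\in X_w$ at which $\sigma^w$ has no pole. Let $X_w=X_1'\cup\dots\cup X_r'$ be the corresponding decompositions. After passing to a subsequence, $q'$ lies in a fixed ball $D_q$ and the sets $U_v$ are distributed among the $X_i'$ in a fixed way. This gives a decomposition of $X$ into $r$ subcurves. By Lemma~\ref{lm:linking}, any two of them have intersection number one at $q$ and zero elsewhere. Thus $q$ is a star point of $X$, and each $X_i'\cap D_q$ is bounded by a single loop $c_b$. On $X_i'\cap D_q$ the differential $\sigma^w$ is a regular section of the dualizing sheaf of $X_i'$. Hence $\int_{c_b}f\,\xi_v(w)=0$ for every polynomial $f$. In the limit $\Res_b(f\eta)=0$ for all $f$, so $\eta$ is holomorphic on the smooth branch $b$. This holds for all branches at $q$, contrary to our assumption.

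\smallskip
\emph{Conclusion.} Let $\Sigma'\subset\Sigma$ be the closed analytic subset where $\tau=0$, or $X_w$ is singular, or two marked points coincide. The image in $A$ of a point $w\in\Sigma$ is determined by its image in $B$, the marked zeros, $\sigma^w$ and $\tau$. The map $W\to A$ is finite, and $B$ is \'etale over the moduli stack. So Proposition~\ref{prop:dim}(a) shows that the part of $\Sigma'$ with $\tau=0$ has dimension at most $N$. By Proposition~\ref{prop:dim}(b), with one more parameter for $\tau$, the same bound holds for the part with $\tau\neq0$.

By \eqref{eq:lower} there is an arc $\Delta\to\Sigma$ through $w_0$ that meets $\Sigma'$ only at the origin. Parameterize it so that $\tau=t^a$. Over the punctured disc, $\xi$ is a family of differentials in $\OM_g(\mu)$. On $U_v$ the section $t^{a\ell(v)}\xi=\xi_v$ converges to $\eta$. This is the required smoothing.
\end{proof}

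\end{document}
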